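\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\Yt}{\widetilde Y}
\newcommand{\ut}{\widetilde u}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The Neretin factors are amplifications\\ of the Higman--Thompson factors}
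\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the von Neumann algebra of the Neretin group $\N_{d,k}$: it is isomorphic to $\LL(V_{d,k})\vt\mathcal B(\ell^2)$, where $V_{d,k}$ is the discrete Higman--Thompson group. The same holds for almost automorphism groups with any nontrivial prescribed local action. Each of these algebras is generated by one unitary $Y\to F(Y)$ in a tensor category, where $F$ is a polynomial functor. We show that a small summand of $F$ can be removed without changing the generated category, and we connect the relevant functors by finitely many such removals.
\end{abstract}

\section*{Introduction}

The von Neumann algebra $\LL(G)$ of a locally compact group $G$ is generated by its left regular representation $\lambda$. Two questions arise in turn: is $\LL(G)$ a factor, and if so, which one? For a discrete group, the first is decided by the infinite conjugacy class condition of Murray and von Neumann. For non-discrete groups, both are mostly understood through examples.

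\begin{itemize}
\item Factors of various types arise from semidirect and restricted products \cite{Bla,Sut}. The Hecke von Neumann algebras of certain Burger--Mozes groups are interpolated free group factors \cite{Mor}.
\item The Neretin groups $\N_{d,k}$ \cite{Ner} are non-discrete, compactly generated and simple \cite{Kap}, and they gave the first such groups without lattices \cite{BCGM}. They are not of type I \cite{CLM,Ari}. Morando \cite{Mor} proved that $\LL(\N_{d,k})$ is a II$_\infty$ factor. He identified the factor of the open subgroup of local isometries as the hyperfinite one, and left the nature of $\LL(\N_{d,k})$ open.
\item The Higman--Thompson groups $V_{d,k}$ are finitely presented, and their II$_1$ factors have been studied independently. The factor $\LL(V_{d,1})$ is full \cite{HO,BZ} and prime \cite{DSK}.
\end{itemize}

We show that the last two families of factors are the same. For a subgroup $D$ of the symmetric group $\Sg_d$, let $\N^D_{d,k}$ be the group of almost automorphisms with local action in $D$ \cite{CDM}. Thus $\N^{\Sg_d}_{d,k}=\N_{d,k}$ and $\N^{\{1\}}_{d,k}=V_{d,k}$. These groups have a natural Haar measure $\mu$, fixed in Section~\ref{s:prelim}. We write $p_K$ for the averaging projection of a compact open subgroup $K$, and $M^t$ for the amplification of a II$_1$ factor $M$ by $t$.

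\begin{mainthm}\label{A}
Let $d\geq2$, $k\geq1$, and let $D\leq\Sg_d$ be nontrivial. There is a trace-preserving isomorphism
\[\LL(\N^D_{d,k})\simeq\LL(V_{d,k})\vt\mathcal B(\ell^2).\]
In particular, $p_K\LL(\N^D_{d,k})p_K\simeq\LL(V_{d,k})^{1/\mu(K)}$ for every compact open subgroup $K$.
\end{mainthm}

For example, let $V=V_{2,1}$ be Thompson's group and let $K\leq\N_{2,1}$ be the automorphism group of the rooted binary tree. Then the Hecke von Neumann algebra of $(\N_{2,1},K)$ is $M_2(\mathbb C)\otimes\LL(V)$.

The isomorphism does not come from the dense inclusion $V_{d,k}\subset\N_{d,k}$. An infinite subgroup of $V_{d,k}$ fixes nonzero vectors in $L^2(\N_{d,k})$, which cannot happen in a multiple of $\ell^2(V_{d,k})$. The proof does not use the factoriality of $\LL(\N_{d,k})$, which is recovered as a consequence.

\begin{maincor}\label{B}
For nontrivial $D$, the algebra $\LL(\N^D_{d,k})$ is a II$_\infty$ factor. Its isomorphism class is independent of $D$ and depends on $k$ only through $\gcd(k,d-1)$. If $\gcd(k,d-1)=1$, it is prime and full.
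\end{maincor}

The factor therefore forgets the local structure of the group. For instance, $\N_{3,k}$ has the same factor as the locally pro-$3$ group obtained from $D=\mathbb Z/3$.

We now describe the method. In a symmetric tensor category, a unitary $Y\to Y^{\otimes d}$ generates the Higman--Thompson factors, and a unitary $Y\to\Sym^d(Y)$ generates the Neretin factors. We consider unitaries $Y\to F(Y)$ for arbitrary polynomial functors $F$. Our main tool, Theorem~\ref{removal}, removes from $F$ a summand of relative trace at most $C^{-n}$, where $n$ measures the degree of $F$, without changing the generated category. The summand $\Sym^n$ has relative trace about $d^n/n!$ at most, which is far below this threshold. Adding many copies of two such summands makes the difference between $Y^{\otimes d}$ and $\Sym^d(Y)$ small enough to be removed as well.

Several ideas have antecedents. The description of Thompson groups by an isomorphism $Y\simeq Y\otimes Y$ appears in \cite{FL}, and the inductive limit of Section~\ref{s:systems} follows Jones \cite{Jon}. Series of Schur functors are the linear analytic functors of \cite{Joy}. Recognizing a modification by a rare marker is a technique from finitary coding \cite{KS}. Inverting a small change of generators by a Lipschitz estimate is familiar from free transport \cite{GS}. The recent isomorphism of the free group factors \cite{OAI} also changes a presentation through small perturbations, by a different mechanism. No result of these works is used in the proof of Theorem~\ref{A}.

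\medskip\noindent\textbf{Organization of the paper.} Section~\ref{s1} introduces systems and relates them to group von Neumann algebras. Section~\ref{s2} proves the removal theorem. Section~\ref{s3} applies it to the Neretin groups.

\tableofcontents

\section{Systems in a Tensor Category}\label{s1}
\subsection{Preliminaries}\label{s:prelim}

The integer $d\geq2$ is fixed throughout.

\paragraph{Almost automorphism groups.}
Put $\Omega=\{1,\dots,d\}^{\mathbb N}$ and $\Omega_k=\{1,\dots,k\}\times\Omega$. A \emph{ball} of $\Omega_k$ is a set $v\Omega$, where $v$ is a nonempty prefix. \emph{Partitions} are always partitions into balls.

For $D\leq\Sg_d$, let $K_D$ be the compact group of automorphisms of the rooted $d$-ary tree whose local permutations all lie in $D$. A map is \emph{standard} on $v\Omega$ if it has the form $v\xi\mapsto v'g(\xi)$ there, with $g\in K_D$. Let $G^D(k,l)$ be the set of homeomorphisms $\Omega_k\to\Omega_l$ that are standard on every ball of some partition. Then $\N^D_{d,k}=G^D(k,k)$.

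A partition $\PP$ defines a subgroup $K_\PP\simeq(K_D)^{\PP}$. These compact open subgroups form a basis at the identity. Set $t_D=|D|^{1/(d-1)}$. Splitting one ball increases $|\PP|$ by $d-1$ and replaces $K_\PP$ by a subgroup of index $|D|$. We can therefore normalize the Haar measure by
\[\mu(K_\PP)=t_D^{-|\PP|}.\]
Since $gK_\PP g^{-1}=K_{g\PP}$ for fine $\PP$, the group is unimodular. Its Plancherel trace takes the value $1_K(g)/\mu(K)$ on $\lambda_gp_K$.

\paragraph{The ambient category.}
The sets $G^{\{1\}}(k,l)$, for $k,l\geq1$, form a countable groupoid. Its von Neumann algebra has a faithful normal semifinite trace $\Tr$, equal to $1$ on identity maps and to $0$ on all other arrows. We regard this algebra as a W$^*$-category with objects $[k]$, so that $\End([k])=\LL(V_{d,k})$.

Let $\CC$ be its completion, whose objects are the projections in countable direct sums of objects $[k]$. Juxtaposition of homeomorphisms defines a tensor product with $[k]\otimes[l]=[k+l]$. Permutation of the blocks defines a symmetry, so $\Sg_N$ acts on $A^{\otimes N}$. We need no unit object. We write $\Tr A$ for the trace of $1_A$, $\|x\|_2=\Tr(x^*x)^{1/2}$, and $mA$ for the direct sum of $m$ copies of $A$. We use three properties.

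\begin{itemize}
\item[(T1)] The tensor product gives a normal trace-preserving embedding of $\End(A)\vt\End(B)$ in $\End(A\otimes B)$.
\item[(T2)] If a permutation $\sigma\neq1$ preserves the list $(A_1,\dots,A_N)$, and $x_i\in\End(A_i)$ are of trace class, then $\Tr(\sigma(x_1\otimes\dots\otimes x_N))=0$.
\item[(T3)] The algebras $\End(A)$ are diffuse. Two objects of the same finite trace that are built from the $[k]$ with $k\equiv1\bmod(d-1)$ are unitarily isomorphic.
\end{itemize}

Properties (T1) and (T2) are immediate on groupoid elements, and follow by normality. Property (T3) holds because $[k]\simeq[k+d-1]$ and $\LL(V_{d,k})$ is a II$_1$ factor. Indeed, any $g\neq1$ moves some ball off itself, and the conjugates of $g$ by elements supported in that ball are distinct.

Let $Y$ be an object of finite trace. A \emph{subcategory based on $Y$} is a family $\Sc$ of weakly closed subspaces of the spaces $\Hom(Y^{\otimes k},Y^{\otimes l})$ that contains the permutations and is closed under composition, adjoints and tensor products. We extend $\Sc$ to countable direct sums using matrices, and to subobjects cut out by projections of $\Sc$. The trace is semifinite on $\Sc$, so there is a trace-preserving conditional expectation $E_\Sc$ onto its morphism spaces.

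\paragraph{Series.}
A \emph{series} is a sequence $A=(A_N)_{N\geq1}$, where $A_N$ is a finite-dimensional unitary representation of $\Sg_N$. Its \emph{degrees} are the $N$ with $A_N\neq0$. It is a \emph{polynomial} if it has finitely many degrees. It is \emph{admissible} if all its degrees are congruent to $1$ modulo $d-1$. A series defines a functor on objects and contractions,
\[A(Y)=\bigoplus_N\big(A_N\otimes Y^{\otimes N}\big)^{\Sg_N}.\]
By (T2),
\[\Tr A(Y)=\sum_N\frac{\dim A_N}{N!}(\Tr Y)^N.\]
Every series is a direct sum of the irreducible ones $S_\tau$, indexed by Young diagrams $\tau$. The trivial representation gives $\Sym^N$, and the regular representation gives $Y^{\otimes N}$. For $D\leq\Sg_d$ we put
\[F_D(Y)=(Y^{\otimes d})^D.\]
This polynomial contains $\Sym^d$ and is a summand of $F_{\{1\}}$.

Sums, tensor products and compositions of series are series. We also use polynomials in several variables, for which degree means total degree. The natural isomorphisms that come from isomorphisms of representations are called \emph{formal}. They are matrices of linear combinations of permutations, so they belong to every subcategory.

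\subsection{Systems and Group von Neumann Algebras}\label{s:systems}

\begin{definition}
Let $F\neq0$ be an admissible polynomial with degrees at least $2$. An \emph{$F$-system} is a pair $(Y,u)$, where $0<\Tr Y<\infty$ and $u:Y\to F(Y)$ is unitary. We denote by $\langle Y,u\rangle$ the smallest subcategory based on $Y$ that contains $u$.

A system $(\Yt,\ut)$, possibly for another polynomial, is an \emph{enlargement} of $(Y,u)$ if $\Yt=Y\oplus J(Y)$ for an admissible series $J$, and the categories $\langle\Yt,\ut\rangle$ and $\langle Y,u\rangle$ have the same morphisms between tensor powers of $\Yt$.
\end{definition}

Being an enlargement is transitive. The trace $t$ of an $F$-system is the unique positive solution of $t=\sum_N\dim F_N\,t^N/N!$. For $F=F_D$, it is $t_D$.

\begin{prop}\label{model}
Let $(Y,u)$ be an $F_D$-system and let $k\geq1$. There is an object $X_k$ of $\langle Y,u\rangle$ whose endomorphism algebra in $\langle Y,u\rangle$ is isomorphic to $\LL(\N^D_{d,k})$, with the same trace. It is a direct sum of subobjects of powers $Y^{\otimes N}$ with $N\equiv k\bmod(d-1)$. If $D$ is trivial, $X_k=Y^{\otimes k}$. Otherwise, $\Tr X_k=\infty$.
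\end{prop}

\begin{proof}
For a partition $\PP$ of $\Omega_k$, let $Y^\PP$ be the tensor product of one copy of $Y$ for each ball. When a ball is split into its $d$ children, applying $u$ to the corresponding factor gives an isometry into the refined product. Let $X_k$ be the inductive limit of the $Y^\PP$, and let $p_\PP$ be the projection onto $Y^\PP$. Taking successive orthogonal complements along a cofinal sequence writes $X_k$ as a direct sum of the required kind. Its trace is $\sup_\PP t_D^{|\PP|}$. We define $X_U$ in the same way for every nonempty clopen set $U$, so that $X_{U\sqcup U'}=X_U\otimes X_{U'}$.

If $g\in G^D(k,l)$ is standard on the balls of $\PP$, it induces a permutation $Y^\PP\to Y^{g\PP}$. These permutations are compatible with refinement, because $\sigma u=u$ for $\sigma\in D$. They define unitaries $\pi(g):X_k\to X_l$ in $\langle Y,u\rangle$, compatible with composition and tensor products. The group $K_\PP$ fixes $Y^\PP$, so $\pi$ is continuous. Since $uu^*$ is the average over $D$, induction on the depth of a refinement shows that $p_\PP$ is the average of $\pi$ over $K_\PP$.

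We claim that
\begin{equation}\label{trace}
\Tr(\pi(g)p_\PP)=t_D^{|\PP|}\,1_{K_\PP}(g)\qquad(g\in\N^D_{d,k}).
\end{equation}
This is clear for $g\in K_\PP$. Suppose $g\notin K_\PP$. By compactness of $gK_\PP$, there is a refinement $\QQ$ such that every $h\in gK_\PP$ is standard on the balls of $\QQ$ and moves one of them off itself. The operator $\pi(g)p_\PP$ is an average of the operators $x=\pi(h)p_\QQ$, so it suffices to prove $\Tr x=0$.

Choose $U\in\QQ$ with $hU\cap U=\emptyset$. Let $a$ be a unitary in $\End_\CC(Y)$. Write $a_U$ and $a_{hU}$ for its copies acting on the tensor factors $X_U$ and $X_{hU}$, extended by zero off $Y$. Then $xa_U=a_{hU}x$ and $x=xa_Ua_U^*$. Hence
\[\Tr x=\Tr(xa_U^*a_{hU}).\]
By (T3) we can let $a$ tend weakly to zero. Then $a_U^*a_{hU}$ tends weakly to zero by (T1), which proves \eqref{trace}.

Thus $\pi$ preserves the trace on the $*$-algebra spanned by the $\lambda_gp_{K_\PP}$. As $p_\PP$ increases to $1$, it extends to a trace-preserving isomorphism of $\LL(\N^D_{d,k})$ onto $\pi(\N^D_{d,k})''$.

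It remains to identify this algebra. Let $p_k$ be the projection of $X_k$ onto $Y^{\otimes k}$. The weakly closed spans of $p_l\pi(G^D(k,l))p_k$ form a subcategory based on $Y$. They are closed under composition because $p_l$ is an average of operators $\pi(h)$. They contain $u$, which comes from the splitting map $\Omega_1\to\Omega_d$. They therefore constitute $\langle Y,u\rangle$. Every partition is carried in a standard way onto the coarsest partition of some $\Omega_l$. Hence $\pi(\N^D_{d,k})''$ and $\End_{\langle Y,u\rangle}(X_k)$ have the same corner under every $p_\PP$, and they are equal.
\end{proof}

\section{Removing a Small Summand}\label{s2}

Fix $\nu\geq2$, and put $n=1+\nu(d-1)$ and $n'=n+d-1$. We write $a\lesssim b$ when $a\leq C^nb$ for a constant $C$ that depends only on $d$.

For a polynomial $F$ whose systems have trace $t$, set
\[\alpha_N=\frac{\dim F_N}{N!}\,t^{N-1}.\]
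These numbers sum to $1$. We call $F$ \emph{$n$-regular} if it contains $\Sym^d$, its degrees lie in $\{d,n,n'\}$, and
\[\alpha_d\geq\tfrac12\qquad\text{or}\qquad\min(\alpha_n,\alpha_{n'})\geq\tfrac1{10}.\]
In this case $t^d/d!\leq t$, so $t\leq d$.

Throughout this section, $F$ is $n$-regular and $(Y,u)$ is an $F$-system of trace $t$. The \emph{weight} of an object is $w(A)=\Tr A/t$. We use the same letter for a series $A$ and the object $A(Y)$. Every morphism that we construct belongs to $\langle Y,u\rangle$.

\subsection{The Cost of a Morphism}

A \emph{test pair} consists of an object $\Yt\supset Y$ of finite trace and a subcategory $\Sc$ based on $\Yt$. The projection onto $Y$ need not belong to $\Sc$. We view a morphism $x:A(Y)\to B(Y)$ as a morphism $A(\Yt)\to B(\Yt)$ that vanishes off $A(Y)$, and we put
\[\Delta(x)=\|x-E_\Sc(x)\|_2.\]
When $\|x\|_2<\infty$, this is the distance from $x$ to $\Sc$.

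\begin{definition}
The \emph{cost} $\kappa(x)\in[0,\infty]$ is the least constant such that $\Delta(x)\leq\kappa(x)\Delta(u)$ for every test pair. The \emph{relative cost} of an isometry with source $A$ is $\kappa(x)/\sqrt{w(A)}$.
\end{definition}

\begin{lemma}\label{calculus}
Fix a test pair.
\begin{enumerate}
\item The function $\Delta$ is a $*$-invariant seminorm bounded by $\|\cdot\|_2$. For contractions, $\Delta(xy)\leq\Delta(x)+\Delta(y)$.
\item Let $P$ be a polynomial in several variables with degrees at most $N$. For nonzero contractions $x_i$ with $\|x_i\|_2<\infty$,
\[\Delta\big(P(x_1,\dots,x_s)\big)\leq N\,\|P(x_1,\dots,x_s)\|_2\,\max_i\frac{\Delta(x_i)}{\|x_i\|_2}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=E_\Sc$. For (1), use $xy-E(x)E(y)=(x-Ex)y+E(x)(y-Ey)$.

For (2), by orthogonality it suffices to treat one multihomogeneous component. It has the form $(1_{\mathbb C^m}\otimes x_{i_1}\otimes\dots\otimes x_{i_M})e$, where $M\leq N$. Here $e$ averages over the group $\Gamma$ of permutations preserving the indices, which also acts on $\mathbb C^m$. By (T2), for any $y_1,\dots,y_M$ with the same sources as these factors,
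\[\|(1\otimes y_1\otimes\dots\otimes y_M)e\|_2^2=\frac m{|\Gamma|}\prod_j\|y_j\|_2^2.\]
Replace the factors $x_{i_j}$ by $Ex_{i_j}$ one at a time. The final result lies in $\Sc$. Since $\|Ex_i\|_2\leq\|x_i\|_2$, the displayed identity bounds each of the $M$ errors as required.
\end{proof}

We will use the following consequences without further comment.
\begin{itemize}
\item Relative costs are subadditive under composition of unitaries, and $u$ has relative cost at most $1$.
\item Applying a polynomial with degrees at most $N$ multiplies the largest relative cost of its arguments by at most $N$.
\item The identity of the source of an isometry $x$ has cost at most $2\kappa(x)$.
\item A formal isomorphism between polynomials in given objects has relative cost at most $N$ times the largest relative cost of the identities of those objects, where $N$ bounds the degrees. Indeed, it is a morphism of $\Sc$ composed with a polynomial in these identities.
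\end{itemize}

Our unitaries will be built in infinitely many stages, as follows.

\begin{lemma}\label{exhaust}
Let $A=\bigoplus_{r\geq0}A_r$ be a series of finite weight. Suppose that there are series $P_r,H_r$ and unitaries
\[U_r:P_r\oplus A_r\to H_r\oplus P_{r+1},\qquad P_0=0,\qquad w(P_r)\to0.\]
Then there is a unitary $A\to\bigoplus_rH_r$ of cost at most $\sum_r\kappa(U_r)$.
\end{lemma}

\begin{proof}
Apply $U_0,\dots,U_R$ in succession, and then project onto $H_0\oplus\dots\oplus H_R$. For a given test pair, extend each $U_r$ by the identity of the other summands evaluated at $\Yt$. These identities and the final projection lie in $\Sc$. The resulting partial isometry $x_R$ therefore satisfies $\Delta(x_R)\leq\sum_{r\leq R}\Delta(U_r)$. Each $x_R$ extends the previous one, and the part of $A$ outside its support has weight $w(P_{R+1})+\sum_{r>R}w(A_r)$. This tends to zero, so $x_R$ converges in $\|\cdot\|_2$ to the required unitary.
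\end{proof}

\subsection{Dividing the Object}

Repeated application of $u$ produces Schur functors with very large multiplicities. This allows us to halve $Y$ repeatedly at moderate cost.

\begin{lemma}\label{halving}
There are admissible series $Z_0,Z_1,\dots$, with $Z_0=Y$, and unitaries $Z_k\to2Z_{k+1}$ of relative cost $\lesssim2^{k/16}$.
\end{lemma}

\begin{proof}
There are at most $2^N$ irreducible representations of $\Sg_N$, each of dimension at most $\sqrt{N!}$. Since $t\leq d$,
\[\eta_j:=\sum_{|\tau|\geq2^j}w(S_\tau)\leq\sum_{N\geq2^j}\frac{(2d)^N}{\sqrt{N!}}\leq c\,2^{-2^j},\]
where $c$ depends only on $d$.

We construct $Z_k=\bigoplus_{j\geq0}Z_{k,j}$ by induction on $k$. Each $Z_{k,j}$ will be an admissible polynomial with degrees in $[2^j,(n')^j]$, and will satisfy $w(Z_{k,j})\leq\eta_{j-1}$ for $j\geq1$. Start with $Z_{0,0}=Y$ and $Z_{0,j}=0$ for $j\geq1$.

Given $Z_k$, put $P_0=0$. For $j=0,1,\dots$, divide all multiplicities by two with remainder:
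\[P_j\oplus Z_{k,j}=2Z_{k+1,j}\oplus R_j,\qquad P_{j+1}=R_j\circ F.\]
Here $R_j$ is multiplicity-free, so $w(P_{j+1})=w(R_j)\leq\eta_j$. The conditions on the degrees and weights of $Z_{k+1,j}$ follow.

The formal isomorphism above, followed by $1\oplus R_j(u)$, is a unitary
\[U_j:P_j\oplus Z_{k,j}\to2Z_{k+1,j}\oplus P_{j+1}\]
of relative cost at most $4(n')^j$. The weight $x_j$ of its source is at most $w(Z_k)=2^{-k}$. It is also at most $2\eta_{j-1}$ when $j\geq1$. Interpolating between these two bounds gives, for all $j\geq0$,
\[\sqrt{x_j}\leq c'\,2^{-k/2+k/16}\,2^{-2^{j-5}},\]
with $c'$ depending only on $d$. Finally,
\[\sum_j(n')^j2^{-2^{j-5}}\leq e^{(\log n')^2/2}\sum_je^{j^2/2}\,2^{-2^{j-5}}\lesssim1.\]
Lemma~\ref{exhaust} gives a unitary $Z_k\to2Z_{k+1}$ of cost $\lesssim2^{-k/2+k/16}$, as required.
\end{proof}

Composing these unitaries gives $Z_l\simeq2^{k-l}Z_k$ for $l\leq k$. In particular, $Y\simeq2^kZ_k$. Transporting $u$ along this identification gives the \emph{branching unitary}
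\begin{equation}\label{branch}
2^kZ_k\longrightarrow F(2^kZ_k).
\end{equation}
All these unitaries, and the identities of $Z_0,\dots,Z_k$, have relative cost $\lesssim2^{k/16}$. Applying Lemma~\ref{exhaust} to the unitaries $Z_k\to Z_{k+1}\oplus Z_{k+1}$ also gives
\begin{equation}\label{binary}
Y\simeq\bigoplus_{k\geq1}Z_k,\qquad\text{at cost }\lesssim\sum_k2^{-k/2+k/16}\lesssim1.
\end{equation}

\subsection{Matching Objects of Equal Trace}

Branching one tensor factor changes the degree from $a$ to $a+N-1$ on a proportion $\alpha_N$ of the trace. We compare objects of different degrees through the corresponding random walk. The \emph{degree walk} lives on the positive integers congruent to $1$ modulo $d-1$, and jumps by $N-1$ with probability $\alpha_N$.

\begin{lemma}\label{renewal}
There is an integer $L\lesssim1$ with the following property. For two initial distributions supported in $[1,N]$ and any integer $l\geq1$, the laws of the first position greater than $N+Ll$ are at total variation distance at most $2^{-l}$.
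\end{lemma}

\begin{proof}
We use Doeblin's argument. In units of $d-1$, the jumps are $1$, $\nu$ and $\nu+1$. The first position beyond a level $b$ lies in $[b+1,b+\nu+1]$.

If $\alpha_d\geq1/2$, then from every point of this interval the walk visits $b+\nu+1$ with probability at least $2^{-\nu}$. Otherwise, it visits $b+\nu^2+\nu+1$ with probability at least $10^{-\nu}$. Indeed, every integer in $[\nu^2,\nu^2+\nu]$ is a sum of $\nu$ terms equal to $\nu$ or $\nu+1$.

In both cases, raising the level by $\nu^2+\nu+1$ multiplies the total variation distance by at most $1-10^{-\nu}$. We can take $L=(d-1)(\nu^2+\nu+1)10^\nu$.
\end{proof}

\begin{lemma}\label{round}
Let $l\geq1$, and let $P,Q$ be admissible polynomials with degrees in $[2,N]$ such that $P(Z_l)$ and $Q(Z_l)$ have weight at most $1$. Put $N'=N+Ll+n'$. There are admissible polynomials $H,P',Q'$ with degrees in $[2,N']$, and unitaries
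\[P(Z_l)\to H(Z_{2l})\oplus P'(Z_{2l}),\qquad Q(Z_l)\to H(Z_{2l})\oplus Q'(Z_{2l})\]
of relative cost $\lesssim(N')^22^{l/8}$, such that
\[\min\big(w(P'(Z_{2l})),\,w(Q'(Z_{2l}))\big)\lesssim(N')^32^{-l}.\]
\end{lemma}

\begin{proof}
Write $Z=Z_{2l}$. The group $\Sg_a$ acts freely on $a$-tuples with distinct entries. Consequently, for any polynomial $R$ and integer $M\geq1$, the degree-$a$ part of $R(MZ)$ formally contains $\binom Ma\dim R_a$ copies of $Z^{\otimes a}$. These copies carry a proportion at least $1-a^2/M$ of its trace. We call them its \emph{free part}.

First use $Z_l\simeq2^lZ$ to replace $P(Z_l)$ by $P(2^lZ)$. Keep the free part and set the rest aside. The weight set aside is at most $N^22^{-l}$.

Now put $M=2^{2l}$, and perform the following operation for $a=2,3,\dots,N+Ll$ in turn. Group the copies of $Z^{\otimes a}$ that are present into packets of $M$. Set aside the incomplete packet. Its weight is at most $\min(1,(t/M)^{a-1})\leq d/M$, because $a\geq2$. Each complete packet is $MZ\otimes Z^{\otimes(a-1)}$. Apply \eqref{branch} to its first factor, and keep only the free part of $F(MZ)$. This sets aside a further weight of at most $(n')^2/M$.

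We have performed at most $N'$ operations, each of relative cost $\lesssim N'2^{l/8}$. All objects obtained are admissible polynomials in $Z$ with degrees in $[2,N']$. The total weight set aside is $\lesssim(N')^32^{-l}$.

Let $\beta_P(a)$ be the weight of the copies of $Z^{\otimes a}$ kept at the end. Start the degree walk from the distribution of the trace of $P(Z_l)$ among degrees, and let $\gamma_P$ be the law of its first position greater than $N+Ll$. By induction on the operations,
\[\beta_P\leq w(P(Z_l))\,\gamma_P.\]
The difference in total mass is the weight set aside.

Do the same for $Q$. Let $H(Z)$ consist of the copies of tensor powers of $Z$ common to the two results, and let $P'(Z)$ and $Q'(Z)$ be the complements, including the parts set aside. By Lemma~\ref{renewal}, the weight of $H(Z)$ is at least
\[(1-2^{-l})\min\big(w(P(Z_l)),w(Q(Z_l))\big)\]
minus the weights set aside on the two sides. This gives the last estimate.
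\end{proof}

\begin{prop}\label{matching}
Let $Z=\bigoplus_{k\in I}Z_k$, where $I\subset\{1,2,\dots\}$ is nonempty. Let $A$ and $B$ be admissible polynomials in the two objects $Y,Z$, with degrees in $[2,(n')^2]$. Suppose that
\[w(A)=w(B)=\delta,\qquad0<\delta\leq\min\big(\tfrac12,\,2n'w(Z)\big).\]
Then there is a unitary $A\to B$ of cost $\lesssim\delta^{1/5}$.
\end{prop}

\begin{proof}
Let $A^{(l)}$ be the summand of $A$ obtained by replacing $Z$ with $\bigoplus_{k\in I,\,k\leq l}Z_k$. The trace of $A$ is a polynomial in $\Tr Z$ with nonnegative coefficients and degree at most $(n')^2$. Therefore
\[w(A)-w(A^{(l)})\leq(n')^2\delta\,\frac{2^{-l}}{w(Z)}\lesssim2^{-l}.\]
Put $l_0=\lceil\log_2(1/\delta)\rceil$ and $l_r=2^rl_0$. Set $A_0=A^{(l_0)}$ and $A_r=A^{(l_r)}\ominus A^{(l_{r-1})}$ for $r\geq1$. Each $A_r$ is a polynomial in $Z_0,\dots,Z_{l_r}$. It can thus be converted into a polynomial in $Z_{l_r}$, with the same degrees, at relative cost $\lesssim2^{l_r/16}$. Define $B_r$ in the same way.

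Start with $P_0=Q_0=0$ and $N_0=(n')^2$. Suppose that $P_r$ and $Q_r$ are polynomials in $Z_{l_r}$ with degrees in $[2,N_r]$. Convert $A_r$ and $B_r$ as above and apply Lemma~\ref{round}. We obtain unitaries
\[U_r:P_r\oplus A_r\to H_r\oplus P_{r+1},\qquad U'_r:Q_r\oplus B_r\to H_r\oplus Q_{r+1}.\]
Their targets are polynomials in $Z_{l_{r+1}}$ with degrees at most $N_{r+1}=N_r+Ll_r+n'$. Summing this recursion gives $N_{r+1}\lesssim l_r$. The relative costs of $U_r$ and $U_r'$ are therefore $\lesssim l_r^22^{l_r/8}$.

Since $w(A)=w(B)$, the same weight remains unmatched on the two sides:
\[\varepsilon_r:=w(P_{r+1})+\sum_{i>r}w(A_i)=w(Q_{r+1})+\sum_{i>r}w(B_i).\]
Both sums over $i$ are $\lesssim2^{-l_r}$, and one of the other two terms is bounded by Lemma~\ref{round}. Hence $\varepsilon_r\lesssim l_r^32^{-l_r}$.

The source of $U_0$ has weight at most $\delta$, and that of $U_{r+1}$ has weight at most $\varepsilon_r$. Consequently
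\[\sum_r\kappa(U_r)\lesssim l_0^2\,2^{l_0/8}\delta^{1/2}+\sum_{r\geq0}l_r^{7/2}\,2^{-l_r/4}\lesssim\delta^{1/5}.\]
The same bound holds for the $U'_r$. By Lemma~\ref{exhaust}, both $A$ and $B$ are isomorphic to $\bigoplus_rH_r$ at cost $\lesssim\delta^{1/5}$.
\end{proof}

\subsection{The Removal Theorem}

\begin{theorem}\label{removal}
There is a constant $C>1$, depending only on $d$, with the following property. Let $F=F_1\oplus F_2$ be $n$-regular, and let $(Y,u)$ be an $F$-system such that $\Tr F_2(Y)\leq C^{-n}\Tr Y$. Then $(Y,u)$ has an enlargement that is an $F_1$-system.
\end{theorem}

\begin{proof}
Put $\delta=w(F_2(Y))$. We may assume $0<\delta\leq1/6$. We first construct a unitary $\ut$ that differs from $u$ only on an object of small trace. We then show that $u$ can be recovered from it.

\medskip\noindent\emph{Step 1: the new object.}
Let $f_1(x)=\sum_N\dim(F_1)_N\,x^N/N!$, so that $f_1(t)=(1-\delta)t$. Write the positive fixed point of $f_1$ as $(1+\varepsilon)t$. Since the degrees of $F_1$ lie in $[2,n']$, we have $\varepsilon>0$ and
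\[(1+\varepsilon)(1-\delta)\leq1\leq(1+\varepsilon)^{n'-1}(1-\delta).\]
It follows that $\delta/n'\leq\varepsilon\leq2\delta$.

Choose $a\in(0,1)$ with $f_1(at)=\varepsilon t$. As $f_1(at)\leq a^2t$, we have $a\geq\sqrt\varepsilon$. Write $a=\sum_{k\in I}2^{-k}$ and put
\[Z=\bigoplus_{k\in I}Z_k,\qquad J=F_1(Z),\qquad\Yt=Y\oplus J.\]
Then $w(Z)=a$, $w(J)=\varepsilon$, and $\Tr F_1(\Yt)=\Tr\Yt$.

By \eqref{binary}, there is an isometry $\varphi:Z\to Y$ of cost $\lesssim1$. Define the \emph{marker} to be the isometry
\[m=F_1(\varphi):J\to F_1(Y).\]
Lemma~\ref{calculus}(2) gives
\begin{equation}\label{marker}
\kappa(m)\leq n'\kappa(\varphi)\sqrt{\varepsilon/a}\lesssim\delta^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 2: the new unitary.}
Write formally $F_1(Y\oplus J)=F_1(Y)\oplus B$. Both $B$ and $J\oplus F_2(Y)$ are admissible polynomials in $Y,Z$ with degrees in $[2,(n')^2]$. They have the same weight $\varepsilon+\delta$, which is at most $1/2$ and at most $2n'a$. Proposition~\ref{matching} gives a unitary
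\begin{equation}\label{omega}
\omega:J\oplus F_2(Y)\to B,\qquad\kappa(\omega)\lesssim\delta^{1/5}.
\end{equation}
Define $W:F_1(Y)\oplus F_2(Y)\to F_1(Y)\oplus B$ by
\[W(\xi,\eta)=\big((1-mm^*)\xi,\ \omega(m^*\xi,\eta)\big).\]
This is an isometry whose range is the orthogonal complement of the range of $m$. Therefore
\[\ut:Y\oplus J\to F_1(\Yt),\qquad\ut|_Y=Wu,\qquad\ut|_J=m,\]
is a unitary. It belongs to $\langle Y,u\rangle$, and $(\Yt,\ut)$ is an $F_1$-system.

\medskip\noindent\emph{Step 3: recovering $u$.}
Take the test pair $(\Yt,\Sc)$ with $\Sc=\langle\Yt,\ut\rangle$. Let $p\in\End(\Yt)$ be the projection onto $Y$. Let $v:\Yt\to J(\Yt)$ be the partial isometry that identifies the summand $J$ of $\Yt$ with $J(Y)\subset J(\Yt)$. Then
\[\iota=(p,v):\Yt\to\Yt\oplus J(\Yt)\]
is an isometry with range $Y\oplus J(Y)$. Regard $m$ as a morphism $J(\Yt)\to F_1(\Yt)$, and $W$ as a morphism $F(\Yt)\to F_1(\Yt\oplus J(\Yt))$, according to our convention. The definition of $\ut$ gives
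\[v=m^*\ut,\qquad p=1-v^*v,\qquad u=W^*F_1(\iota)\,\ut.\]

Since $\Delta(\ut)=0$, the first two identities yield
\[\Delta(v)\leq\Delta(m),\qquad\Delta(p)\leq2\Delta(m),\qquad\Delta(\iota)\leq3\Delta(m).\]
We have $\|F_1(\iota)\|_2=\|\iota\|_2$ and $\|F_1(p)\|_2\leq\|p\|_2$. Lemma~\ref{calculus}(2) thus gives
\[\Delta(F_1(\iota))\leq3n'\Delta(m),\qquad\Delta(F_1(p))\leq2n'\Delta(m).\]
The two components of $W$ are $F_1(p)-mm^*$ and $\omega(m^*\oplus1)$, where $1$ can be taken to be the identity of $F_2(\Yt)$. Hence
\[\Delta(W)\leq(2n'+3)\Delta(m)+\Delta(\omega).\]
Combining the third identity with \eqref{marker} and \eqref{omega}, we obtain
\[\Delta(u)\leq(5n'+3)\Delta(m)+\Delta(\omega)\leq C_1^n\,\delta^{1/5}\,\Delta(u),\]
where $C_1\geq1$ depends only on $d$. Take $C=(2C_1)^5$. Then $\Delta(u)\leq\Delta(u)/2$. As $\Delta(u)$ is finite, it vanishes.

It follows that $u,m,p$ and $\iota$ belong to $\Sc$. In particular, $\Sc$ contains all morphisms of $\langle Y,u\rangle$ between tensor powers of $Y$. Let $x:\Yt^{\otimes k}\to\Yt^{\otimes l}$ belong to $\langle Y,u\rangle$. Then $\iota^{\otimes l}x(\iota^{\otimes k})^*$ is a matrix of such morphisms, so $x\in\Sc$. The reverse inclusion holds because $\ut\in\langle Y,u\rangle$. Thus $(\Yt,\ut)$ is an enlargement of $(Y,u)$.
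\end{proof}

\section{Application: Neretin Groups}\label{s3}
\subsection{A Common Source for All Local Actions}

\begin{theorem}\label{common}
There is a system $(Y,u)$ in $\CC$ that, for every $D\leq\Sg_d$, has an enlargement which is an $F_D$-system.
\end{theorem}

\begin{proof}
Let $C$ be the constant of Theorem~\ref{removal}. Choose $\nu$, and hence $n$ and $n'$, so large that
\[\delta_0:=\frac{2d^{n'}}{n!}\leq\min\Big(C^{-n},\frac1{40}\Big).\]
For $s>0$, put
\[j(s)=\Big\lfloor\frac{n!}{2s^{n-1}}\Big\rfloor,\qquad j'(s)=\Big\lfloor\frac{(n')!}{2s^{n'-1}}\Big\rfloor,\]
and define
\[F_{D,s}=F_D\oplus j(s)\Sym^n\oplus j'(s)\Sym^{n'}.\]

We check that $F_{D,s}$ is $n$-regular. Let $t\leq d$ be the trace of its systems, and put $r=t/s$. The object $\Sym^n\oplus\Sym^{n'}$ has weight at most $\delta_0$. Hence, for $N\in\{n,n'\}$,
\begin{equation}\label{weights}
\tfrac12r^{N-1}-\delta_0\leq\alpha_N\leq\tfrac12r^{N-1}.
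\end{equation}
Suppose $\alpha_d<1/2$. Then $r^{n-1}+r^{n'-1}>1$, which forces $r^{n-1}>1/2$. Since $n'-1\leq2(n-1)$, we also have $r^{n'-1}>1/4$. By \eqref{weights}, both $\alpha_n$ and $\alpha_{n'}$ are at least $1/8-1/40=1/10$. This proves regularity. Moreover, \eqref{weights} and $\alpha_n\leq1$ give $t\leq3s$.

Choose $s_0>0$ with $(3s_0)^{d-1}\leq\delta_0$, and let $F=F_{\{1\},s_0}$. Let $t$ be the positive solution of the trace equation for $F$. Choose a subobject $Y$ of a multiple of $[1]$ with $\Tr Y=t$. Then $F(Y)$ also has trace $t$, and (T3) provides a unitary $u:Y\to F(Y)$.

Fix $D$. The summand $F_{\{1\}}\ominus F_D$ of $F$ has weight at most $t^{d-1}\leq\delta_0$. Theorem~\ref{removal} removes it and gives an enlargement that is an $F_{D,s_0}$-system.

Now let $s$ increase from $s_0$ to infinity. The pair $(j(s),j'(s))$ reaches $(0,0)$ after finitely many jumps, and at each jump each coordinate drops by at most one. Every jump therefore removes a summand of weight at most $\delta_0$ from an $n$-regular polynomial. Applying Theorem~\ref{removal} at each jump, we arrive at an $F_D$-system. By transitivity, it is an enlargement of $(Y,u)$.
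\end{proof}

\subsection{Identification of the Factors}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $(Y,u)$ be given by Theorem~\ref{common}, and put $\Sc=\langle Y,u\rangle$. Choose an enlargement $(Y_1,u_1)$ for the trivial group and an enlargement $(Y_D,u_D)$ for $D$. Both generate the restriction of $\Sc$ to their own objects. Proposition~\ref{model} therefore gives trace-preserving isomorphisms
\[\End_\Sc(Y_1^{\otimes k})\simeq\LL(V_{d,k}),\qquad\End_\Sc(X_k)\simeq\LL(\N^D_{d,k}),\]
where $X_k$ is constructed from $(Y_D,u_D)$.

The object $Y_D$ is an admissible series in $Y$, and $Y$ is a summand of $Y_1$. Hence, in $\Sc$, the object $X_k$ embeds into a countable direct sum of powers $Y_1^{\otimes N}$ with $N\equiv k\bmod(d-1)$. Each such power is isomorphic to $Y_1^{\otimes k}$ in $\Sc$, because $u_1:Y_1\to Y_1^{\otimes d}$ is unitary.

It follows that $\End_\Sc(X_k)$ is a corner of the II$_\infty$ factor $\LL(V_{d,k})\vt\mathcal B(\ell^2)$, with the induced trace. The corresponding projection has trace $\Tr X_k=\infty$, so it is equivalent to $1$. This proves the first assertion. The second follows from $\Tr p_K=1/\mu(K)$.
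\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
By Pardo's theorem \cite{Par,DMP}, the groups $V_{d,k}$ and $V_{d,k'}$ are isomorphic whenever $\gcd(k,d-1)=\gcd(k',d-1)$. Together with Theorem~\ref{A}, this gives the first assertions.

If $\gcd(k,d-1)=1$, our factor is thus an amplification of $\LL(V_{d,1})$. The latter is prime by \cite{DSK}. It is full by \cite{Eff}, since $V_{d,1}$ is not inner amenable \cite{HO,BZ}. Both properties are preserved by amplification.
\end{proof}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item By Theorem~\ref{A}, every question about Neretin factors that is invariant under amplification is equivalent to the same question about Higman--Thompson factors. This includes the stable isomorphism problem, the fundamental group, and the existence of Cartan subalgebras.
\item The unitaries of Section~\ref{s2} are infinite sums, whose convergence we establish only in $\|\cdot\|_2$. The proof gives no isomorphism of the reduced C$^*$-algebras.
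\end{enumerate}

\end{document}
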